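# Every countably infinite group has an unbounded Cayley graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group has the Bergman property if it has finite diameter with respect to every generating set. Bergman asked whether a countably infinite group can have this property. We prove that it cannot. The same holds for rings, fields, Lie rings and quasigroups, and for their expansions by finitely many operations. These results follow from a dichotomy for arbitrary countably generated algebras. The proof uses a form of secret sharing in which probability measures are replaced by ultrafilters.

## 1. Introduction

### The problem and previous results

For a subset $X$ of a group $G$, let $B_k(X)$ be the set of products of at most $k$ elements of $X\cup X^{-1}$. The group $G$ has the **Bergman property** if for every generating set $X$ there is a $k$ with $B_k(X)=G$. Such groups are also called *Cayley bounded*, or *of finite width*.

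Shelah [13] constructed an uncountable example, and Bergman [2] proved that all infinite symmetric groups have the property. Bergman then asked:

> Is there a countably infinite group with the Bergman property?

This is Question 8 of [2], and it is recorded in the Kourovka Notebook [7, Problem 16.88]. It is stated as open by Le Maître and Wesolek [8, §2.2] and by Schneider [12]. Bergman returned to it in [3, §6]. There he observed that for general algebras the answer is yes, because of examples such as a chain regarded as a lattice.

To our knowledge, the best previous results exclude particular classes of groups.

* Infinite finitely generated groups are excluded trivially. Infinite abelian groups were excluded by Bergman [2].
* Khelif [6] excluded countably infinite subgroups of compact groups, and infinite solvable-by-finite groups. His proofs appear in [8, §2.2].
* Schneider [12] excluded $\mathrm{GL}_n(K)$, and $\mathrm{SL}_n(K)$ for $n\ge2$, over all infinite fields $K$, including the locally finite ones.

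Some authors use the name "Bergman property" for *strong boundedness*, which also requires that $G$ not be the union of a countable chain of proper subgroups [4]. A countably infinite group trivially fails that stronger condition. This does not answer the question. Indeed, Khelif announced Cayley bounded groups that are unions of such chains (see [2, §3]).

### New results

We answer Bergman's question.

**Theorem A.** *Every countably infinite group has a generating set whose Cayley graph has infinite diameter.*

The Bergman property passes to quotients, so every countable quotient of a group with the property is finite. Corson and Shelah [5] constructed strongly bounded groups of cardinality $\aleph_1$ in ZFC. Hence the least cardinality of an infinite group with the Bergman property is exactly $\aleph_1$.

Our proof works in the general setting of [3]. An *algebra* is a nonempty set $A$ with a family of operations of finite arity, and $\langle X\rangle$ is the subalgebra generated by $X$. The algebra has the Bergman property if, for every generating set $X$, there is a $k$ such that every element is the value at elements of $X$ of a term with at most $k$ symbols.

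Call $S\subseteq A$ **small** if $\langle S\cup F\rangle\ne A$ for every finite $F\subseteq A$. We also use the following exchange condition:

$$\text{for all }x,y\in A\text{ there is }z\in A\text{ with }x\in\langle y,z\rangle\text{ and }y\in\langle x,z\rangle. \tag{E}$$

It holds, with $z=xy$, whenever the operations of $A$ include those of a group (product and inverse) or of a quasigroup (product and both divisions).

**Theorem B.** *Let $A$ be a countably infinite algebra with finitely many operations. If $A$ has the Bergman property, then $A$ is a union of finitely many small subalgebras, and* (E) *fails.*

*In particular, no countably infinite ring, field, Lie ring, loop or quasigroup has the Bergman property, even after finitely many arbitrary operations are added.*

In [3, §6] Bergman also proposed studying a weaker condition, which counts only the number of generators used. He noted that the Prüfer group $\mathbb Z(p^\infty)$, a union of cyclic groups, satisfies it. We show that the condition forces a similar structure in general.

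**Theorem C.** *Let $A$ be a countably generated algebra satisfying* (E), *with any number of operations; for example, a countable group or a countably generated module over any ring. Suppose that for every generating set $X$ there is a $k$ such that every element of $A$ lies in a subalgebra generated by at most $k$ elements of $X$. Then, for some integer $N$, the algebra $A$ is the union of an ascending chain of subalgebras each generated by at most $N$ elements.*

All three theorems come from one statement. A **scale** on an algebra $A$ is a sequence of maps $\Gamma_1,\Gamma_2,\ldots$ from subsets of $A$ to subsets of $A$, together with integers $t_k\ge1$, such that for all $X\subseteq A$,

$$\Gamma_k(X)\subseteq\langle X\rangle,\qquad \Gamma_k(X)=\bigcup\{\Gamma_k(Y):Y\subseteq X,\ |Y|\le t_k\}. \tag{1}$$

In particular, each $\Gamma_k$ preserves inclusions. We call $A$ **$\Gamma$-bounded** if for every generating set $X$ there is a $k$ with $\Gamma_k(X)=A$.

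**Theorem D.** *Let $A$ be a countably generated algebra with a scale $\Gamma$. If $A$ is $\Gamma$-bounded, then at least one of the following holds.*

**(I)** *$A$ is a union of finitely many small subalgebras.*

**(II)** *There are integers $k$ and $N$ such that every finite subset of $A$ is contained in $\Gamma_k(Y)$ for some $Y\subseteq A$ with $|Y|\le N$.*

Section 7 gives limits on possible extensions. In particular, we construct a countable group with an infinite normal subgroup that is bounded in every Cayley graph of the group.

### The idea

Suppose that $A$ is $\Gamma$-bounded and that (I) fails.

In Section 3 we use boundedness to split each $a\in A$ into a fixed number of "shares". Together with a fixed finite set, the shares generate a subalgebra containing $a$. Each single share is distributed according to one ultrafilter $U$, independent of $a$.

In Section 4 we split the shares again and again. Each round doubles the number of shares needed to learn anything about $a$. The key point is that for each $t$, groups of $t$ shares have only finitely many possible joint distributions, over all $a$ and all sufficiently deep iterations.

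In Section 5 we form a generating set from shares of deeper and deeper level. A short word involves only a few shares. If (II) fails, the finiteness just described lets us keep some element out of reach of all such words, which contradicts boundedness.

Splitting shares recursively is a standard device in secret sharing; see, for example, [1]. The selection in Section 5 follows the pattern of the usual ultrafilter proof of Ramsey's theorem. The proofs of Theorems A–D use no outside result other than the existence of ultrafilters.

## 2. Ultrafilter conventions

Write $[r]=\{1,\ldots,r\}$. Powers of sets are Cartesian powers. If $E\subseteq A$ and $x\in A^r$, then $E\cup x$ denotes the union of $E$ with the set of entries of $x$.

An *ultrafilter of dimension $r$* is an ultrafilter on $A^r$. Principal ultrafilters are allowed. There is exactly one ultrafilter of dimension $0$, which we denote by $\varepsilon$.

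A statement holds *for $p$-most $x$* if the set of $x$ satisfying it belongs to $p$. This quantifier commutes with negation, finite conjunction and finite disjunction.

We use three standard operations.

**Marginals.** For $I\subseteq[r]$ and $x\in A^r$, let $x|_I$ be the subtuple indexed by $I$, in increasing order of indices. If $p$ has dimension $r$, its marginal $p|_I$ has dimension $|I|$ and is defined by
$$D\in p|_I\iff x|_I\in D\text{ for $p$-most }x.$$
A marginal of a marginal of $p$ is a marginal of $p$.

**Products.** The ultrafilter $p\otimes q$ is defined by
$$D\in p\otimes q\iff\text{for $p$-most $x$, for $q$-most $y$, }(x,y)\in D.$$
Dimensions add. The product is associative, with identity $\varepsilon$, but it is not commutative in general. If a set $I$ of coordinates of $p_1\otimes\cdots\otimes p_s$ meets the $i$th block of coordinates in $I_i$, then
$$(p_1\otimes\cdots\otimes p_s)|_I=p_1|_{I_1}\otimes\cdots\otimes p_s|_{I_s}. \tag{2}$$

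**Limits.** Let $q$ have dimension $r$, and let $\Phi(b)$, for $b\in A^r$, be ultrafilters of a common dimension. Define an ultrafilter of that dimension by
$$D\in\lim_{b\to q}\Phi(b)\iff D\in\Phi(b)\text{ for $q$-most }b.$$
Then
$$\Big(\lim_{b\to q}\Phi(b)\Big)\Big|_I=\lim_{b\to q}\big(\Phi(b)|_I\big),\qquad \lim_{b\to q}\Psi(b|_L)=\lim_{c\to q|_L}\Psi(c), \tag{3}$$
where $L\subseteq[r]$ and $\Psi$ is any such family indexed by $A^{|L|}$.

The identities (2) and (3) follow directly from the definitions.

## 3. From boundedness to shares

Throughout this section, $A$ is $\Gamma$-bounded, $A$ is generated by $a_1,a_2,\ldots$, and alternative (I) fails.

If $S$ is small, so is $\langle S\rangle$. Thus no finite family of small sets covers $A$, and the complements of the small sets have the finite intersection property. Fix an ultrafilter $U$ on $A$ containing all these complements. Then **no member of $U$ is small**.

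So each $S\in U$ generates $A$ together with some finite set. We first make this finite set independent of $S$.

**Lemma 3.1.** *There is a finite $F_0\subseteq A$ such that $\langle F_0\cup S\rangle=A$ for all $S\in U$.*

*Proof.* Suppose not. Then every finite subset of $A$ lies in a proper subalgebra that belongs to $U$.

We construct proper subalgebras $H_n\in U$ and finite sets $R_n$, for $n\ge1$. Write
$$E_n=R_1\cup\cdots\cup R_n,\qquad K_n=H_1\cap\cdots\cap H_n,$$
with $E_0=\varnothing$ and $K_0=A$. We require
$$E_{n-1}\subseteq H_n,\qquad R_n\subseteq K_{n-1},\qquad a_n\in\langle E_n\rangle,\qquad \langle E_n\cup K_n\rangle=A. \tag{4}$$
The last condition also holds for $n=0$.

At stage $n$, choose a proper subalgebra $H_n\in U$ containing $E_{n-1}$. Since $K_n\in U$, there is a finite set $C$ with $\langle C\cup K_n\rangle=A$. Since $\langle E_{n-1}\cup K_{n-1}\rangle=A$, there is a finite $R_n\subseteq K_{n-1}$ with
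$$C\cup\{a_n\}\subseteq\langle E_{n-1}\cup R_n\rangle.$$
This gives (4).

The set $X=\bigcup_nR_n$ generates $A$. The first two conditions in (4) give $R_n\subseteq H_j$ for every $j\ne n$. So each element of $X$ lies outside $H_j$ for at most one $j$.

By $\Gamma$-boundedness and (1), there is a $t$ such that every element of $A$ lies in a subalgebra generated by at most $t$ elements of $X$. Therefore
$$\text{each element of $A$ lies outside $H_j$ for at most $t$ indices $j$.} \tag{5}$$

Partition the positive integers into $t+1$ infinite sets $I_0,\ldots,I_t$, and put $L_i=\bigcap_{j\in I_i}H_j$. By (5), the subalgebras $L_0,\ldots,L_t$ cover $A$.

Each $L_i$ is small. Indeed, by (5), a finite set $F$ lies in all but finitely many $H_j$. It therefore lies in some $H_j$ with $j\in I_i$, and then $\langle L_i\cup F\rangle\subseteq H_j\ne A$. Thus (I) holds, a contradiction. ∎

Next we make the bound independent of $S$.

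**Lemma 3.2.** *There are a finite $F\subseteq A$ and an integer $k$ such that $\Gamma_k(F\cup S)=A$ for all $S\in U$.*

*Proof.* Suppose not. Start with $E_0=F_0$ and $S_0=A$. Given a finite set $E_{n-1}$ and $S_{n-1}\in U$, choose $S_n\in U$ with
$$\Gamma_n(E_{n-1}\cup S_n)\ne A.$$
After intersecting with $S_{n-1}$, we may assume $S_n\subseteq S_{n-1}$. By Lemma 3.1, there is a finite $R_n\subseteq S_n$ with $a_n\in\langle F_0\cup R_n\rangle$. Put $E_n=E_{n-1}\cup R_n$.

The set $X=\bigcup_nE_n$ generates $A$. For every $n\ge1$ we have $X\subseteq E_{n-1}\cup S_n$, so $\Gamma_n(X)\ne A$. This contradicts $\Gamma$-boundedness. ∎

**Proposition 3.3.** *There are a finite set $F\subseteq A$, an integer $m\ge1$, and ultrafilters $p_a$ of dimension $m$, one for each $a\in A$, such that:*

1. *$a\in\langle F\cup x\rangle$ for $p_a$-most $x$;*
2. *every one-dimensional marginal of $p_a$ equals $U$.*

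*Proof.* Take $F$ and $k$ from Lemma 3.2, and put $m=t_k$. For $a\in A$, let
$$D_a=\{x\in A^m:a\in\langle F\cup x\rangle\}.$$
Let $S\in U$. Since $a\in\Gamma_k(F\cup S)$, condition (1) shows that $a$ lies in the subalgebra generated by $F$ and at most $m$ elements of $S$. Padding with elements of $S$ gives $D_a\cap S^m\ne\varnothing$.

The sets $D_a\cap S^m$, for $S\in U$, are thus nonempty, and this family is closed under finite intersections. Let $p_a$ be an ultrafilter containing them all. It contains $D_a$. Each of its one-dimensional marginals contains $U$, and hence equals $U$. ∎

## 4. Sharing the shares

Fix $F$, $m$, $U$ and $(p_a)_{a\in A}$ as in Proposition 3.3. For an ultrafilter $q$ of dimension $r$, define
$$Tq=\lim_{(b_1,\ldots,b_r)\to q}\ p_{b_1}\otimes\cdots\otimes p_{b_r}.$$
This has dimension $mr$. Its coordinates form $r$ consecutive blocks of size $m$.

Let $q_{a,0}$ be the principal ultrafilter at $a\in A$, and let $q_{a,d}=Tq_{a,d-1}$ for $d\ge1$. Thus $q_{a,d}$ has dimension $m^d$.

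**Lemma 4.1.** *For all $a$ and $d$, we have $a\in\langle F\cup x\rangle$ for $q_{a,d}$-most $x$.*

*Proof.* This is clear for $d=0$. Let $d\ge1$. By induction, $q_{a,d-1}$-most tuples $b=(b_1,\ldots,b_r)$ satisfy $a\in\langle F\cup b\rangle$. Fix such a $b$. For $(p_{b_1}\otimes\cdots\otimes p_{b_r})$-most $x$, all the $b_i$ lie in $\langle F\cup x\rangle$, and hence so does $a$. The claim follows from the definition of the limit. ∎

The next lemma is the heart of the proof.

**Lemma 4.2.** *For every $t\ge0$, the set*
$$\mathcal M_t=\big\{\,q_{a,d}|_I\ :\ a\in A,\ d\ge0,\ 2^d>t,\ I\subseteq[m^d],\ |I|=t\,\big\}$$
*is finite.*

*Proof.* We use induction on $t$. We have $\mathcal M_0=\{\varepsilon\}$.

Let $t\ge1$, and take $a,d,I$ as in the definition. Then $d\ge1$, so $q_{a,d}=Tq$ with $q=q_{a,d-1}$.

Let $i_1<\cdots<i_s$ be the indices of the blocks that meet $I$. Let $J_l\subseteq[m]$ be the set of positions that $I$ occupies in block $i_l$. Call $\mathbf J=(J_1,\ldots,J_s)$ the *pattern* of $I$. The pattern does not record the indices $i_l$. The sets $J_l$ are nonempty and their sizes add up to $t$. So the possible patterns form a finite set that depends only on $t$ and $m$.

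By (2) and (3),
$$q_{a,d}|_I=\lim_{b\to q}\ \big(p_{b_{i_1}}|_{J_1}\big)\otimes\cdots\otimes\big(p_{b_{i_s}}|_{J_s}\big). \tag{6}$$
Whenever $|J_l|=1$, the $l$th factor equals $U$, whatever $b_{i_l}$ is. Put
$$L=\{i_l:|J_l|\ge2\}.$$
The product in (6) therefore has the form $\Psi_{\mathbf J}(b|_L)$, where the function $\Psi_{\mathbf J}$ depends only on the pattern. Explicitly, the $l$th factor of $\Psi_{\mathbf J}(c)$ is $U$ if $|J_l|=1$. It is $p_{c_j}|_{J_l}$ if $J_l$ is the $j$th term of $\mathbf J$ that has size at least $2$.

By (3),
$$q_{a,d}|_I=\lim_{c\to q|_L}\Psi_{\mathbf J}(c).$$
So $q_{a,d}|_I$ is determined by the pair $(\mathbf J,\,q|_L)$.

Now $|L|\le t/2<2^{d-1}$. Hence $q|_L=q_{a,d-1}|_L$ belongs to $\mathcal M_0\cup\cdots\cup\mathcal M_{\lfloor t/2\rfloor}$, which is finite by induction. There are thus only finitely many possible pairs $(\mathbf J,\,q|_L)$. ∎

## 5. Choosing the generators

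The next proposition does not assume $\Gamma$-boundedness.

**Proposition 5.1.** *Let $\Gamma$ be a scale on $A$ for which* (II) *fails. Let $q_1,q_2,\ldots$ be ultrafilters on finite powers of $A$. Suppose that, for each $t$, only finitely many ultrafilters of dimension $t$ occur among the marginals of all the $q_n$.*

*Let $F\subseteq A$ be finite, and let $D_n\in q_n$ for each $n$. Then there are tuples $x_n\in D_n$ such that the set*
$$X=F\cup x_1\cup x_2\cup\cdots$$
*satisfies $\Gamma_k(X)\ne A$ for every $k$.*

*Proof.* Let $\mathcal R$ be the set of all finite products of marginals of the $q_n$. It contains $\varepsilon$ and every $q_n$. It is closed under products and, by (2), under marginals.

Let $\mathcal R_k$ be the set of members of $\mathcal R$ of dimension at most $t_k$. This set is finite. Indeed, after deleting factors equal to $\varepsilon$, each member is a product of at most $t_k$ marginals of the $q_n$, each of dimension at most $t_k$.

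For a finite set $E\subseteq A$, call $h\in A$ **$k$-safe for $E$** if, for every $\rho\in\mathcal R$,
$$h\notin\Gamma_k(E\cup y)\quad\text{for $\rho$-most }y. \tag{7}$$
Taking $\rho=\varepsilon$ shows that such an $h$ lies outside $\Gamma_k(E)$.

*Claim 1. If (7) holds for all $\rho\in\mathcal R_k$, then $h$ is $k$-safe for $E$.*

Suppose that (7) fails for some $\rho\in\mathcal R$ of dimension $r$. Then $h\in\Gamma_k(E\cup y)$ for $\rho$-most $y$. By (1), for each such $y$ there is an $I\subseteq[r]$ with $|I|\le t_k$ and $h\in\Gamma_k(E\cup y|_I)$. There are finitely many sets $I$, so one of them works for $\rho$-most $y$. Then (7) fails for $\rho|_I\in\mathcal R_k$.

*Claim 2. For every finite $E$ and every $k$, some element of $A$ is $k$-safe for $E$.*

Let $\sigma$ be the product, in any order, of all members of $\mathcal R_k$, and let $r$ be its dimension. Each member of $\mathcal R_k$ is a marginal of $\sigma$. So, by Claim 1, every $h$ that is not $k$-safe for $E$ satisfies
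$$h\in\Gamma_k(E\cup y)\quad\text{for $\sigma$-most }y\in A^r.$$
Suppose that no element is $k$-safe for $E$. Intersecting finitely many members of $\sigma$, we see that every finite subset of $A$ lies in $\Gamma_k(E\cup y)$ for some $y\in A^r$. This is (II) with $N=|E|+r$, contrary to hypothesis.

*Claim 3. If $h$ is $k$-safe for $E$, then for each $n$, it is $k$-safe for $E\cup x$ for $q_n$-most $x$.*

Let $\rho\in\mathcal R_k$. Applying (7) to $q_n\otimes\rho\in\mathcal R$ gives
$$\text{for $q_n$-most $x$, for $\rho$-most $y$,}\qquad h\notin\Gamma_k(E\cup x\cup y).$$
Since $\mathcal R_k$ is finite, $q_n$-most $x$ have this property for all $\rho\in\mathcal R_k$ at once. Now apply Claim 1.

We now construct finite sets $F=E_0\subseteq E_1\subseteq\cdots$ and elements $h_1,h_2,\ldots$ such that $h_k$ is $k$-safe for $E_n$ whenever $k\le n$.

At stage $n\ge1$, use Claim 2 to choose an element $h_n$ that is $n$-safe for $E_{n-1}$. Then $h_k$ is $k$-safe for $E_{n-1}$ for all $k\le n$. By Claim 3, for $q_n$-most $x$, each of these $n$ elements $h_k$ is $k$-safe for $E_{n-1}\cup x$. Choose such a tuple $x_n$ in $D_n$, and put $E_n=E_{n-1}\cup x_n$.

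Let $X=\bigcup_nE_n$. By (1), we have $\Gamma_k(X)=\bigcup_{n\ge k}\Gamma_k(E_n)$, and this set does not contain $h_k$. ∎

## 6. Proofs of the theorems

**Proof of Theorem D.** Let $a_1,a_2,\ldots$ generate $A$. Suppose that $A$ is $\Gamma$-bounded and that both (I) and (II) fail. Sections 3 and 4 provide a finite set $F$ and ultrafilters $q_{a,d}$. Put
$$q_n=q_{a_n,n},\qquad D_n=\{x\in A^{m^n}:a_n\in\langle F\cup x\rangle\}.$$
By Lemma 4.1, we have $D_n\in q_n$.

Fix $t$. The $t$-dimensional marginals of those $q_n$ with $2^n>t$ lie in the finite set $\mathcal M_t$ of Lemma 4.2. Only finitely many $n$ remain, and each $q_n$ has only finitely many marginals.

Proposition 5.1 therefore applies. It gives a set $X$ with $\Gamma_k(X)\ne A$ for all $k$. This set contains $F$ and the entries of a member of each $D_n$. Thus $\langle X\rangle$ contains every $a_n$, so $X$ generates $A$. This contradicts $\Gamma$-boundedness. ∎

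To exclude alternative (I), we adapt the argument behind B. H. Neumann's covering lemma [10].

**Lemma 6.1.** *An algebra satisfying* (E) *is not a union of finitely many small subalgebras.*

*Proof.* Suppose that $A=H_1\cup\cdots\cup H_r$, where the $H_i$ are small subalgebras and $r$ is minimal. Small subalgebras are proper, so $r\ge2$ and we may fix $x\notin H_1$.

Given $y\in H_1$, choose $z$ as in (E). Since $x\in\langle y,z\rangle$, we have $z\notin H_1$. So $z\in H_i$ for some $i\ge2$, and then $y\in\langle H_i\cup\{x\}\rangle$.

Thus the $r-1$ subalgebras $\langle H_i\cup\{x\}\rangle$, for $i\ge2$, cover $A$. They are small, which contradicts minimality. ∎

**Proof of Theorem A.** Let $G$ be a countable group with the Bergman property. Apply Theorem D with $\Gamma_k=B_k$ and $t_k=k$. Lemma 6.1 excludes (I), so (II) holds for some $k$ and $N$. If $|Y|\le N$, then $|B_k(Y)|\le(2N+1)^k$. Hence every finite subset of $G$ has at most $(2N+1)^k$ elements, and $G$ is finite. ∎

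**Proof of Theorem B.** Let $\Gamma_k(X)$ be the set of values, at elements of $X$, of terms with at most $k$ symbols. This is a scale with $t_k=k$. Since there are finitely many operations, $|\Gamma_k(Y)|$ is bounded for finite $Y$ in terms of $k$ and $|Y|$. As $A$ is infinite, (II) fails. Theorem D gives (I), and Lemma 6.1 then shows that (E) fails. ∎

**Proof of Theorem C.** Use the scale
$$\Gamma_k(X)=\bigcup\{\langle Y\rangle:Y\subseteq X,\ |Y|\le k\},\qquad t_k=k.$$
The hypothesis says that $A$ is $\Gamma$-bounded. By Theorem D and Lemma 6.1, there is an $N$ such that every finite subset of $A$ lies in a subalgebra generated by at most $N$ elements.

Let $a_1,a_2,\ldots$ generate $A$. Starting with $Y_0=\varnothing$, choose sets $Y_n$ with $|Y_n|\le N$ and $Y_{n-1}\cup\{a_n\}\subseteq\langle Y_n\rangle$. The subalgebras $\langle Y_n\rangle$ form the required chain. ∎

## 7. Limits of the results

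Both alternatives in Theorem D are needed. A countably infinite set with no operations has the Bergman property, and satisfies (I) but not (II). The group $\mathbb Z(p^\infty)$ is $\Gamma$-bounded for the scale used in Theorem C, and satisfies (II) but not (I).

Two natural strengthenings of Theorem A are also false.

### A prescribed infinite subgroup cannot always be made unbounded

**Proposition 7.1.** *There is a countable nilpotent group $G$ with an infinite central subgroup $Z$ such that $Z\subseteq B_{22}(X)$ for every generating set $X$ of $G$.*

*Proof.* Write $[x,y,z,w]=[[[x,y],z],w]$, both in groups and in Lie algebras. As a group word, this has length $22$.

Let $Z$ be an $\mathbb F_2$-vector space with a countably infinite basis, and let $Z_n$ be the span of the first $n$ basis vectors. For an $\mathbb F_2$-space $V$, let $L_4(V)$ be the degree-four component of the free Lie algebra on $V$.

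Fix $n,c\ge1$. We claim that for large $s$, and for $V$ of dimension $c(3s+1)$, there is a linear map $\varphi:L_4(V)\to Z_n$ with the following property.

> $(*)$ Whenever $x_1,\ldots,x_s,y_1,\ldots,y_s,z_1,\ldots,z_s,w\in V$ are linearly independent, the elements $\varphi([x_i,y_j,z_k,w])$ exhaust $Z_n$.

For any such list, the $s^3$ brackets are linearly independent. Indeed, they are nonzero and have distinct multidegrees with respect to a basis of $V$ extending the list. Their images under a uniformly random linear map $\varphi$ are therefore independent and uniform in $Z_n$. A union bound over all lists and all elements of $Z_n$ shows that $(*)$ fails with probability at most
$$2^{c(3s+1)^2}\cdot2^n\cdot(1-2^{-n})^{s^3}.$$
This is less than $1$ for large $s$, which proves the claim.

Recursively choose integers $s_n$, spaces $V_n$ of dimension $d_n=c_n(3s_n+1)$, and maps $\varphi_n:L_4(V_n)\to Z_n$ satisfying $(*)$, where $c_n=2^{d_1+\cdots+d_{n-1}}$.

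Let $N_n$ be the free nilpotent group of class $4$ and rank $d_n$, and let $\pi_n:N_n\to V_n$ be its abelianization modulo $2$. By the Magnus–Witt theorem [9, Chapter 5], the central subgroup $\gamma_4(N_n)$ is the degree-four component of the free Lie ring of rank $d_n$, with commutators corresponding to Lie brackets. So $\varphi_n$ induces a surjective homomorphism $\gamma_4(N_n)\to Z_n$.

Add these homomorphisms to obtain a surjection $\psi:\bigoplus_n\gamma_4(N_n)\to Z$, and put
$$G=\Big(\bigoplus_nN_n\Big)\Big/\ker\psi.$$
Then $G$ is countable and nilpotent, and $Z$ is identified with a central subgroup of $G$. The maps $\pi_n$ induce surjections $G\to V_n$, and each element of $G$ is killed by all but finitely many of them. For $x,y,z,w\in G$ we have
$$[x,y,z,w]=\sum_j\varphi_j\big([\pi_jx,\pi_jy,\pi_jz,\pi_jw]\big)\in Z. \tag{8}$$

Let $X$ generate $G$, and let $\zeta\in Z$, say $\zeta\in Z_l$. Choose $w\in X$ with $\pi_lw\ne0$. Let $n\ge l$ be the greatest index with $\pi_nw\ne0$.

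The set $X$ contains $d_n$ elements whose images form a basis of $V_n$. By the pigeonhole principle, $3s_n+1$ of them have the same image under $(\pi_1,\ldots,\pi_{n-1})$. We can discard one of these so that the images in $V_n$ of the remaining $3s_n$, together with $\pi_nw$, are linearly independent.

By $(*)$, there are $x,y,z$ among these elements for which the $n$th term of (8) equals $\zeta$. The terms with $j<n$ vanish because $\pi_jx=\pi_jy$. The terms with $j>n$ vanish because $\pi_jw=0$. Thus $\zeta=[x,y,z,w]\in B_{22}(X)$. ∎

### The locally compact analogue fails

For topological groups, one can restrict attention to open generating sets; see Rosendal [11] for topological versions of the Bergman property. Theorem A might suggest that every noncompact, second countable, locally compact group has an open generating set of infinite diameter. This is false.

Let $G=\mathbb Q_p\rtimes K$, where $K=\mathbb Z_p^\times$, and let $X$ be an open generating set. The sets $B_l(X)$, for $l\ge2$, are open and exhaust $G$. Since $K$ is compact, $K\subseteq B_l(X)$ for some $l$.

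The set $X$ contains elements $(b,u)$ with $|b|_p$ arbitrarily large, since otherwise it would lie in a proper subgroup. For each such element, $KXK$ contains every translation of absolute value $|b|_p$. Any $c$ with $|c|_p<|b|_p$ is the sum of two such translations, namely $b$ and $c-b$. Hence $G=KXKXK=B_{3l+2}(X)$.
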